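\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\half}{\tfrac12}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rad}{\operatorname{rad}}
\title{The third moment of cubic Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an unconditional asymptotic formula, with two main terms, for the mean value of $|L(\frac12,\chi)|^2L(\frac12,\chi)$ over the cubic residue characters of squarefree modulus in the Eisenstein field. The proof uses the functional equations of Kubota's cubic and sextic Dirichlet series to continue a series in four variables to one side of a hyperplane through its central point.
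\end{abstract}

\section{Introduction}

The moments of the central values in a family of $L$-functions are the subject of precise conjectures, see \cite{CFKRS} and \cite{DGH}. For quadratic Dirichlet characters the third moment was evaluated by Soundararajan, \cite{So}, and the fourth by Shen and Stucky, \cite{SS}, following Li, \cite{Li}. For characters of a fixed order greater than two, the root number is a Gauss sum which is not multiplicative in the modulus. To our knowledge, the asymptotic formulas in the literature for such families over number fields stop at the second moment. In this paper we evaluate a third moment in the cubic family.

Let $F=\Q(\sqrt{-3})$ and let $\OO$ be its ring of integers. Let $\FF$ be the set of squarefree $m\in\OO$ with $m\equiv1 \pmod 9$. For $m\in\FF$ the cubic residue symbol defines a primitive Hecke character $\chi_m$ of conductor $(m)$. Fix a smooth function $W$ with compact support in $(0,\infty)$. Our main result, proven in Section \ref{sec:main}, is
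\begin{multline}\label{main}
\sum_{m\in\FF}W\Bigl(\frac{Nm}{X}\Bigr)\,|L(\half,\chi_m)|^2L(\half,\chi_m)\\
=c_2X(\log X)^2+c_1X\log X+O_\varepsilon\bigl(X(\log X)^{\frac12+\varepsilon}\bigr).
\end{multline}
Here $c_2$ is $\int W$ times an explicit positive Euler product, see Theorem \ref{thm:main}.

In Section \ref{sec:mds} we study the Dirichlet series $\ZZ(v,u_1,u_2,u_3)$ which generates the shifted moment. Applying the functional equation to some of the three $L$-functions changes the power of the root number in the sum over $m$. The square of a cubic Gauss sum is essentially a sextic Gauss sum. As a result, five of the eight possible choices turn the sum over $m$ into a Kubota series. The five functional equations continue $\ZZ$ in five directions, which positively span the hyperplane $3v+u_1+u_2+u_3=0$. This accounts for the whole moment, except for the part in which three character sums all have length $X^{1/3}$ up to powers of $\log X$. That part is bounded in absolute value in Section \ref{sec:mean}.

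The first moment of this family was evaluated by Luo, \cite{Luo}. First and second moments with correction factors were treated by Friedberg, Hoffstein and Lieman, \cite{FHL}, and by Diaconu, \cite{Di}. The second moment over $\FF$ is due to David, de Faveri, Dunn and Stucky, \cite{DDDS}. It was extended to characters of all orders by Diaconu, Ion, Pa\c sol and Popa, \cite{DIPP}, and sharpened by de Faveri, \cite{dF}. Our use of Bochner's theorem and of a squarefree sieve follows \cite{DGH} and \cite{DIPP}.

As a tool we need an upper bound for a twisted fourth moment which loses only a power of a logarithm. We prove it in Sections \ref{sec:fe} and \ref{sec:mean}, but the method is not ours. Enlarging a family by perfect powers goes back to Heath-Brown, \cite{HB1}, \cite{HB2}, and combining this with the functional equation in a recursion is the idea of \cite{Li}. For characters of higher order one places the enlargement between two Poisson summations, and cancels the principal characters by subtracting a second product of the same length. As far as we know, these two devices originate in the work of OpenAI on sextic characters, \cite{OAI}, see also \cite{Liu}. No result of these two preprints is assumed here.

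The conjectures also predict a term $c_0X$ and a power saving in \eqref{main}. We obtain neither, since we do not continue $\ZZ$ across the hyperplane above. Nor do we treat the mean values of $L(\frac12,\chi_m)^3$ and $|L(\frac12,\chi_m)|^3$.

\section{Preparations}

\subsection{Basic notations}
Denote the norm by $N$. An element of $\OO$ is primary if it is $1 \bmod 3$. Let $I$ be the set of primary elements prime to $2$. We identify it with the set of ideals prime to $6$. Unless stated otherwise, $a,b,c,d,e,f,k,p,r$ lie in $I$ and $p$ is prime. Note that $Np\ge7$. We write $\rad a$ for the product of the primes dividing $a$ and $\nu(a)$ for their number.

For $n\in\{3,6\}$ let $\Omega_n$ be the quotient of $(\OO\otimes\Z_2)^\times\times(\OO\otimes\Z_3)^\times$ by its $n^{th}$ powers. An \emph{$n$-class function} is a function on $I$ which factors through $\Omega_n$. For example, $a \bmod 9$ is a $3$-class function. The reciprocity laws state that $(\frac ab)_3=(\frac ba)_3$ and $(\frac ab)_6=\pm(\frac ba)_6$, with a sign depending only on the classes of $a,b$ in $\Omega_6$. If $u\in\OO$ divides a power of $6$ then $a\mapsto(\frac ua)_n$ is an $n$-class function.

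For any $m\in\OO$ and $a\in I$ put $\chi_m(a)=(\frac ma)_3$. For $m\in\FF$ this agrees with the Hecke character $(x)\mapsto(\frac xm)_3$, whose value at $(\sqrt{-3})$ is $1$. A character of $I$ is called \emph{admissible} if it has the form $\chi=\eta\chi_f$, where $\eta$ is a character of $\Omega_6$ and $f$ is cubefree. We put $q(\chi)=N\rad f$. Such a $\chi$ comes from a Hecke character of finite order whose conductor has norm $\asymp q(\chi)$. We write
$$L^*(s,\chi)=\sum_{a\in I}\chi(a)Na^{-s},\qquad \zeta^*(s)=L^*(s,1).$$

The letter $C$ denotes an absolute constant which may change from line to line. The Mellin transform of $V$ is $\widetilde V$. We write $d^*\tau=(1+|\tau|)^{-J}d\tau$, where $J$ is fixed and as large as needed. Implied constants may depend on $J$ and on finitely many derivatives of the weight functions.

\subsection{Gauss sums}
Put $\psi(z)=\exp\bigl(2\pi i\operatorname{Tr}(z/\sqrt{-3})\bigr)$ and $\kappa=2\pi/\sqrt3$. If $K$ is a function on $\OO/(q)$ and $M>0$, Poisson summation gives
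\begin{equation}\label{poisson}
\sum_{m\in\OO}K(m)\exp\Bigl(-\frac{\kappa Nm}{M}\Bigr)=\frac{M}{\sqrt{Nq}}\sum_{h\in\OO}\widehat K(h)\exp\Bigl(-\frac{\kappa M\,Nh}{Nq}\Bigr),
\end{equation}
where $\widehat K(h)=Nq^{-1/2}\sum_{m \bmod q}K(m)\psi(hm/q)$. For $n\in\{2,3,6\}$ define
$$g_n(k,c)=Nc^{-1/2}\sum_{x\bmod c}\Bigl(\frac xc\Bigr)_n\psi\Bigl(\frac{kx}c\Bigr),\qquad\gamma(c)=g_3(1,c).$$
The last definition applies to all primary $c$. If $(c,c')=(a,c)=1$ then
\begin{equation}\label{gmult}
g_n(k,cc')=\Bigl(\frac c{c'}\Bigr)_n\Bigl(\frac{c'}c\Bigr)_ng_n(k,c)g_n(k,c'),\quad
g_n(ak,c)=\overline{\Bigl(\frac ac\Bigr)}_ng_n(k,c).
\end{equation}
For $l\ge1$, the sum $g_n(p^j,p^l)$ vanishes unless either $j=l-1$, or $j\ge l$ and $n\mid l$. In all cases
\begin{equation}\label{gbound}
|g_n(p^j,p^l)|\le Np^{\min(j,l)/2}.
\end{equation}
For squarefree $c$ we have $|g_n(1,c)|=1$.

Put $\Gamma_0(s)=\kappa^{-s}\Gamma(s)$ and $\Lambda(u,\chi)=\Gamma_0(\half+u)L(\half+u,\chi)$, where $L$ has all its Euler factors. For $m\in\FF$, Hecke's functional equation reads
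\begin{equation}\label{hecke}
\gamma(m)\Lambda(u,\overline{\chi}_m)=Nm^{-u}\Lambda(-u,\chi_m).
\end{equation}

\begin{lem}\label{lem:sextic}
There is a $6$-class function $\Psi_0$ such that $\gamma(c)^2=\Psi_0(c)g_6(1,c)$ for all squarefree $c\in I$.
\end{lem}
\begin{proof}
The Hasse--Davenport product formula at each prime dividing $c$ gives
$$g_6(1,c)\overline{\gamma(c)}=\overline{\Bigl(\frac2c\Bigr)}_3\,\gamma(c)g_2(1,c).$$
By Hecke's reciprocity formula for quadratic Gauss sums, see Chapter VIII of \cite{He}, $g_2(1,c)=\frac12\sum_{y\bmod2}\psi(-cy^2/4)$. This depends only on the class of $c$ in $(\OO/4)^\times$ modulo squares.
\end{proof}

\subsection{Kubota's Dirichlet series}
Let $n\in\{3,6\}$ and let $\Psi$ be an $n$-class function with $|\Psi|\le1$. Define
$$D(w;k,\Psi)=\sum_{c\in I}\frac{\Psi(c)g_n(k,c)}{Nc^w},\qquad \mathcal D(w;k,\Psi)=\zeta^*(nw-\tfrac n2+1)D(w;k,\Psi).$$
Note that $D(w;k,\Psi)\ll1$ for $\re w\ge2$, uniformly in $k$.

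\begin{thm}[\cite{Ku}, \cite{KP}]\label{thm:kubota}
The function $\bigl((w-\frac12)^2-n^{-2}\bigr)\mathcal D(w;k,\Psi)$ is entire and of finite order in vertical strips. Moreover,
$$\mathcal D(w;k,\Psi)=Nk^{\frac12-w}\sum_{\Psi'}t_{\Psi,\Psi'}(w;k)\,\mathcal D(1-w;k,\Psi'),$$
where $\Psi'$ runs over the characters of $\Omega_n$. The coefficients $t_{\Psi,\Psi'}(w;k)$ are linear in $\Psi$ and depend on $k$ only through its class in $\Omega_n$. They are holomorphic and of polynomial growth on $-1\le\re w\le0$.
\end{thm}

For $n=3$ this form of the theorem is Theorem 1 of \cite{BB}. For $n=6$ see Section 5 of \cite{EP}, restated in Theorem 2.4 and formulas (3.1) and (3.10) of \cite{BH}, where the coefficients are expressed through Tate $\gamma$-factors at $2$ and $\sqrt{-3}$. These sources sum over $S$-integers. Choosing representatives in $I$ and absorbing the change of additive character into $\Psi$ gives the form above. By the Phragm\'en--Lindel\"of principle,
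\begin{equation}\label{kubconv}
\bigl((w-\half)^2-n^{-2}\bigr)\mathcal D(w;k,\Psi)\ll\bigl(Nk\,(1+|w|)\bigr)^C\qquad(-1\le\re w\le2).
\end{equation}

\subsection{Smooth character sums}
A \emph{weight} is a smooth function supported in $[\frac12,2]$. For a weight $V$, $A>0$ and $t\in\R$ define
\begin{equation}\label{mellin}
\begin{split}
T_\chi(A,t;V)&=A^{-1/2}\sum_{a\in I}\chi(a)Na^{-it}V(Na/A)\\
&=\frac1{2\pi i}\int_{(2)}\widetilde V(s)A^{s-\frac12}L^*(s+it,\chi)\,ds.
\end{split}
\end{equation}
We omit $t$ and $V$ when they are fixed. Choose a real weight $U$ such that $\sum_{j\ge0}U(x/2^j)=1$ for $x\ge1$, and put $V_\sigma(x)=x^{-\frac12-\sigma}U(x)$.

\begin{lem}\label{lem:reflect}
Let $\chi$ be admissible and non-principal. For each $A'\in\{1,2,4,\dots\}$ choose $\sigma=\sigma(A')\in\{-\frac14,0,J\}$, with $\sigma=J$ for all large $A'$. Then
$$T_\chi(A,t;V)\ll\sum_{A'}\Bigl(\frac{q(\chi)(1+|t|)^2}{AA'}\Bigr)^{\sigma}\int_\R|T_\chi(A',t+\tau;V_\sigma)|\,d^*\tau.$$
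\end{lem}
\begin{proof}
Write the functional equation as $L^*(s,\chi)=G(s)L^*(1-s,\overline\chi)$. The factor $G$, which includes the Euler factors above $6$, is holomorphic for $\re s\le\frac34$. For $-\frac14\le\sigma\le J$ it satisfies $G(\half-\sigma+iy)\ll(q(\chi)(1+|y|)^2)^\sigma$. Move the contour in \eqref{mellin} to $\re s=\half-J$, expand $L^*(1-s-it,\overline\chi)$ and insert the partition of unity. Then move the contour of the term indexed by $A'$ to $\re s=\half-\sigma(A')$ and take absolute values.
\end{proof}

\begin{lem}\label{lem:orth}
Suppose that $\sum_k|\alpha_k|\le X^{10}$ and that $\alpha_k=0$ unless $N\rad k\le X^{0.46}$. Then
$$\sum_{m\in\OO,\ Nm\le2X}\Bigl|\sum_k\alpha_k\chi_m(k)\Bigr|^2\ll1+X\sum_{k_1k_2^2\text{ is a cube}}|\alpha_{k_1}\alpha_{k_2}|.$$
In particular, for $A,B\ge1$ with $AB\le X^{0.45}$ we have, uniformly in $t$ and $\eta$,
\begin{equation}\label{short}
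\sum_{Nm\le2X}|T_{\eta\chi_m}(A)|^2\ll X,\qquad\sum_{Nm\le2X}|T_{\eta\chi_m}(A)T_{\eta\chi_m}(B)|^2\ll X\log X.
\end{equation}
\end{lem}
\begin{proof}
Insert the factor $\exp(-\kappa Nm/X)$ and open the square. Unless $k_1k_2^2$ is a cube, $m\mapsto\chi_m(k_1)\overline{\chi_m(k_2)}$ is a non-principal character to a modulus of norm at most $X^{0.92}$. Its contribution is then negligible by \eqref{poisson}.

The sum on the right is at most $\bigl(\sum_r(\sum_k|\alpha_{kr^3}|^2)^{1/2}\bigr)^2$, by Minkowski's inequality. We now use the standard bound
\begin{equation}\label{energy}
\#\{ab=a'b' : Na,Na'\le2A,\ Nb,Nb'\le2B\}\ll AB\log(2+AB).
\end{equation}
For the product in \eqref{short} we split $r^3=r_1r_2$ with $r_1\mid a$ and $r_2\mid b$. The term indexed by $r$ is then $\ll Nr^{-5/4}(\log X)^{1/2}$. For the single sum it is $\ll Nr^{-3/2}$.
\end{proof}

\section{A functional equation for a positive form}\label{sec:fe}

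In this section $\beta$ is a function supported on the squarefree $c\in I$ with $Y/4\le Nc\le4Y$. Write $\|\beta\|$ for its $\ell^2$ norm and put
$$\beta_\tau(c)=\beta(c)Nc^{i\tau},\qquad\beta^*(c)=\overline{\beta(c)\gamma(c)}.$$
Then $\beta^{**}=\beta$. For $m\in\OO$ and $M>0$ define
$$Q_\beta(m)=\sum_{e^2\mid m}Ne\,\Bigl|\sum_c\beta(ec)\chi_m(c)\Bigr|^2,\qquad
\Sigma(M;\beta)=\sum_{m\ne0}Q_\beta(m)\exp\Bigl(-\frac{\kappa Nm}M\Bigr).$$
The term $e=1$ is the one we want to bound. The other terms play the role of the correction polynomials in \cite{FHL}: they make Poisson summation exact for moduli with a common factor.

\begin{lem}\label{lem:dual}
$\displaystyle\Sigma(M;\beta)\ll M\|\beta\|^2+\frac MY\int_\R\Sigma\bigl(64Y^2/M;(\beta^*)_\tau\bigr)\,d^*\tau.$
\end{lem}
\begin{proof}
For squarefree $c_1,c_2$ write $d=(c_1,c_2)$ and $c_i=db_i$. Define
$$K_{c_1,c_2}(m)=\chi_m(b_1)\overline{\chi_m(b_2)}\prod_{p\mid d}\bigl(1-1_{p\mid m}+Np\,1_{p^2\mid m}\bigr).$$
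Expanding the product shows that $Q_\beta(m)=\sum\beta(c_1)\overline{\beta(c_2)}K_{c_1,c_2}(m)$. Thus the matrix $K(m)$ is positive semidefinite.

We compute the Fourier transform of $K_{c_1,c_2}$ modulo $c_1c_2=b_1b_2d^2$. The factor at $p\mid d$ is invariant under units and is its own Fourier transform modulo $p^2$. Hence, by the Chinese remainder theorem,
$$\widehat K_{c_1,c_2}(h)=\gamma(b_1)\Bigl(\frac{b_2d^2}{b_1}\Bigr)_3\ \overline{\gamma(b_2)\Bigl(\frac{b_1d^2}{b_2}\Bigr)_3}\ \overline{K_{c_1,c_2}(h)}
=\gamma(c_1)\overline{\gamma(c_2)}\ \overline{K_{c_1,c_2}(h)}.$$
The second equality uses cubic reciprocity and \eqref{gmult}. Now add the non-negative term $m=0$ to $\Sigma(M;\beta)$ and apply \eqref{poisson}. Since $K_{c_1,c_2}(0)=Nc_1\cdot1_{c_1=c_2}$, the term $h=0$ equals $M\|\beta\|^2$.

For $h\ne0$ put $y=N(c_1c_2)/Y^2\in[\frac1{16},16]$ and $x=\kappa M\,Nh/Y^2$. Mellin inversion, with a smooth cutoff to $[\frac1{32},32]$, gives
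$$y^{-1/2}\exp(-x/y)=\int_\R\phi_x(\tau)y^{i\tau}d\tau,\qquad\phi_x(\tau)\ll\exp(-x/64)(1+|\tau|)^{-J}.$$
For given $h$ and $\tau$, the sum over $c_1,c_2$ has the same absolute value as the form $K(h)$ evaluated at the pair $(\beta^*)_{-\tau}$, $(\beta^*)_\tau$. By Cauchy--Schwarz this is at most $Q_{(\beta^*)_{-\tau}}(h)+Q_{(\beta^*)_\tau}(h)$.
\end{proof}

\begin{lem}\label{lem:amplify}
For $H>0$ and $P\ge1000$,
$$\Sigma(H;\beta)\ll P^{-1/3}\log P\,\log(2+HP)\,\Sigma(2HP;\beta).$$
\end{lem}
\begin{proof}
We claim that $Q_\beta(h)\le2Q_\beta(hp^3)$. If $p\mid h$, every term of the first sum is a term of the second. Suppose that $p\nmid h$ and $e^2\mid h$. Put $S_j=\sum_{p\nmid c}\beta(ep^jc)\chi_h(c)$. The term of $Q_\beta(h)$ indexed by $e$ is $Ne\,|S_0+\chi_h(p)S_1|^2$. The terms of $Q_\beta(hp^3)$ indexed by $e$ and $ep$ add up to $Ne\,(|S_0|^2+Np\,|S_1|^2)$. This proves the claim. Now average over the primes with $Np\le P^{1/3}$, noting that $h'\ne0$ has at most $\log Nh'$ representations as $hp^3$.
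\end{proof}

\begin{thm}\label{thm:descent}
For $M\ge1$ and $P\ge1000$,
$$\Sigma(M;\beta)\ll M\|\beta\|^2+P^{2/3}\log^2(P+Y)\Bigl(Y\|\beta\|^2+\int_\R\Sigma(M/P;\beta_\tau)\,d^*\tau\Bigr).$$
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:dual}, then Lemma \ref{lem:amplify} with $H=64Y^2/M$, and then Lemma \ref{lem:dual} again.
\end{proof}

\section{Mean value estimates}\label{sec:mean}

\subsection{Products of two character sums}
Fix $t$ and $V$. Put $R_\chi(A,B)=T_\chi(A)T_\chi(B)$. This is a sum over pairs $a,b$. Let $R^\flat_\chi(A,B)$ be its part in which $ab$ is squarefree. Let $\lambda^{\pm}(r,r')$ be the multiplicative functions defined by
$$\sum_{i,j\ge0}\lambda^\pm(p^i,p^j)x^iy^j=\bigl((1+x+y)(1-x)(1-y)\bigr)^{\pm1}.$$
Then
\begin{equation}\label{conv}
R_\chi(A,B)=\sum_{r,r'}\frac{\lambda^-(r,r')\chi(rr')}{N(rr')^{\frac12+it}}R^\flat_\chi\Bigl(\frac A{Nr},\frac B{Nr'}\Bigr),
\end{equation}
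and the same formula with $\lambda^+$ expresses $R^\flat$ through $R$. The multiplicative functions $\epsilon^\pm(k)=\sum_{rr'=k}|\lambda^\pm(r,r')|$ satisfy $\epsilon^\pm(p)=0$ and $\epsilon^\pm(p^l)\ll2^l$. Since $2<\sqrt7$,
\begin{equation}\label{epssum}
\sum_{Nk\le D}\epsilon^\pm(k)Nk^{-1/2}\ll\log^C(2+D).
\end{equation}

A \emph{block} $\BB_\chi$ is an expression of one of the following two kinds.
\begin{enumerate}
\item $R_\chi(A,B)$. Its \emph{height} is $H=\max(AB,A,B)$.
\item $R_\chi(A,B)-R_\chi(A',B')$, where $AB=A'B'$. Its \emph{height} is $H=\max(A,B,A',B')$.
\end{enumerate}
In both cases its \emph{length} is $Y=AB$. We define $\BB^\flat_\chi$ by replacing $R$ with $R^\flat$. Dividing $A,A'$ by $Nr$ and $B,B'$ by $Nr'$ gives a block of the same kind, of no greater length or height. We call it a \emph{contraction} of $\BB$.

Let $\rho=\eta\chi_f$ be admissible and let $0\ne m\in\OO$. Denote by $\chi^{(m)}$ the admissible character inducing $\rho\chi_m$. Denote by $r(m)\in I$ the largest divisor of $m$ composed of primes $p$ such that $p\mid f$ or $p^2\mid m$. Collecting terms according to $c=ab$, write $\BB^\flat_{\rho\chi_m}=\sum_c\beta(c)\chi_m(c)$.

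\begin{lem}\label{lem:point}
Let $\delta_m$ be $1$ if $\chi^{(m)}$ is principal and $0$ otherwise. Then
$$Q_\beta(m)\ll C^{\nu(r(m))}\log^C(2+Y)\Bigl(\int_\R|L^*(\half+it+i\tau,\chi^{(m)})|^4d^*\tau+\delta_mH\Bigr).$$
\end{lem}
\begin{proof}
Put $\chi=\chi^{(m)}$ and $\mathcal I=\int|L^*(\half+it+i\tau,\chi)|\,d^*\tau$. By \eqref{mellin}, for all $A>0$,
$$T_\chi(A)=\delta_m\bigl(\operatorname*{Res}_{s=1}\zeta^*(s)\bigr)\widetilde V(1-it)A^{\frac12-it}+O(\mathcal I).$$
If $\delta_m=1$ then $\widetilde V(1-it)\mathcal I\ll1$. In a block of the second kind the two products of main terms cancel. Hence every contraction of $\BB_\chi$ is $\ll\mathcal I^2+\delta_mH^{1/2}$.

The characters $\chi$ and $\rho\chi_m$ differ only at primes dividing $r(m)$. By M\"obius inversion, the inverse of \eqref{conv} and \eqref{epssum}, every contraction of $\BB^\flat_{\rho\chi_m}$ satisfies the same bound multiplied by $4^{\nu(r(m))}\log^C(2+Y)$. Finally, let $e$ be squarefree with $e^2\mid m$. Then $e\mid r(m)$, and $\sum_c\beta(ec)\chi_m(c)$ is $\rho(e)Ne^{-\frac12-it}$ times a sum of $2^{\nu(e)}$ such contractions, one for each factorization of $e$.
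\end{proof}

\subsection{The fourth moment}
For an admissible $\rho=\eta\chi_f$ and $M\ge1$ define
$$\mathcal S(M,\rho,t)=\sum_m|L^*(\half+it,\rho\chi_m)|^4,$$
where $m$ runs over the squarefree elements of $I$ with $(m,f)=1$ and $Nm\le M$. Fix $B_0\ge1$. We call a positive function $\Phi$ on $[3,\infty)$ a \emph{majorant} if $\Phi(Z)/Z$ is non-decreasing, $\Phi(yZ)\le y^{B_0+3}\Phi(Z)$ for $y\ge1$, and
$$\mathcal S(M,\rho,t)\le\Phi\bigl(3Mq(\rho)(1+|t|)^2\bigr)\quad\text{for all }M,\rho,t.$$

\begin{lem}\label{lem:block}
Let $\Phi$ be a majorant. Let $M\ge1$, $P\ge1000$ and $Z\ge3Mq(\rho)(1+|t|)^2$. For a block of length $Y\le Z$ and height $H$,
$$\sum_{0<Nm\le M}|\BB^\flat_{\rho\chi_m}|^2\ll M\log Z+\log^C(PZ)\Bigl(P^{2/3}(Y+M^{1/3}H)+P^{-1/3}\Phi(Z)\Bigr).$$
The exponent $C$ is absolute. The implied constant depends on $\Phi$ only through $B_0$.
\end{lem}
\begin{proof}
The left hand side is $\ll\Sigma(M;\beta)$, and $\|\beta\|^2\ll\log Z$ by \eqref{energy}. We apply Theorem \ref{thm:descent} and then Lemma \ref{lem:point}, noting that replacing $\beta$ by $\beta_\tau$ only shifts $t$. Split the resulting sum over $m$ into the ranges $Nm\le M'=2^jM/P$, $j\ge0$, with weights $\ll\exp(-2^j)$. Only $M'\ge1$ occurs.

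Write $m=um_1r$, where $u$ divides a power of $6$, $r=r(m)$ and $m_1\in I$ is squarefree and prime to $fr$. Then $\chi^{(m)}=\rho'\chi_{m_1}$. Here $\rho'$ is admissible and depends only on $u$ and $r$. It satisfies $q(\rho')\le q(\rho)Nr_0$, where $r_0$ is the product of the primes dividing $r$ but not $f$. Therefore
\begin{align*}
\sum_{0<Nm\le M'}C^{\nu(r(m))}|L^*(\half+it',\chi^{(m)})|^4
&\le\Phi\bigl(3M'q(\rho)(1+|t'|)^2\bigr)\sum_{N(ur)\le M'}\frac{C^{\nu(r)}Nr_0}{N(ur)}.
\end{align*}
The last sum is $\ll\log^C(2M')$, since each Euler factor is $1+O(1/Np)$. For $t'=t+\tau$, the value of $\Phi$ is at most $P^{-1}\bigl(2^j(1+|\tau|)^2\bigr)^{B_0+3}\Phi(Z)$. This gives the term involving $\Phi$.

If $\delta_m=1$ then $m=um_0a^3$, where $m_0$ is determined by $f$. The sum of $C^{\nu(r(m))}$ over these $m$ with $Nm\le M'$ is $\ll{M'}^{1/3}\log^C(2M')$. This gives the term involving $H$.
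\end{proof}

\begin{thm}\label{thm:fourth}
There is an absolute constant $B_0$ such that, with $Z=3Mq(\rho)(1+|t|)^2$,
$$\mathcal S(M,\rho,t)\ll Z(\log Z)^{B_0}.$$
\end{thm}
\begin{proof}
Let $\varepsilon>0$ and $\Phi_0(Z)=Z(\log Z)^{B_0}+\varepsilon Z^3$. By the convexity bound, there is a least finite $K$ for which $K\Phi_0$ is a majorant. We must bound $K$ independently of $\varepsilon$.

Let $Z\ge3Mq(\rho)(1+|t|)^2$ and $P_0\ge1000$. Consider a block with $Y\le Z$ and $H\le Z^{2/3}$. Apply Lemma \ref{lem:block} to its contractions with $P=P_0(\log Z)^{C_1}$, and sum by \eqref{conv}, \eqref{epssum} and Minkowski's inequality. Choosing first $C_1$ and then $B_0$ to be large absolute constants, we obtain
\begin{equation}\label{blockE}
\sum_{0<Nm\le M}|\BB_{\rho\chi_m}|^2\ll E(Z):=\bigl(P_0+P_0^{-1/4}K\bigr)\frac{\Phi_0(Z)}{(\log Z)^{10}}.
\end{equation}
The implied constants in this proof are independent of $P_0$ and $\varepsilon$.

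Let $\mathcal N(A)=\sum_m|T_{\rho\chi_m}(A,t;V)|^4$, where $m$ runs over those terms of $\mathcal S$ for which $\rho\chi_m$ is non-principal. We bound it in four ranges. Since $Z$ may be enlarged and $E(yZ)\le y^{B_0+3}E(Z)$, a bound for $A\le Z^\theta$ extends to all $A$, and to $t+\tau$ in place of $t$, at the cost of a fixed power of $(1+A/Z^\theta)(1+|\tau|)$. This cost is absorbed in Lemma \ref{lem:reflect} when $J$ is large.

If $1\le A\le Z^{1/3}$ then $R(A,A)$ has height at most $Z^{2/3}$. So $\mathcal N(A)\ll E(Z)$.

If $A=Z^{2/3}$ we use Lemma \ref{lem:reflect} with $\sigma=0$ for $A'\le Z^{1/3}$ and $\sigma=J$ otherwise. This gives $\mathcal N(Z^{2/3})\ll E(Z)\log^4Z$.

If $Z^{1/3}<A\le Z^{1/2}$ we put $B=A^2Z^{-2/3}\in[1,Z^{1/3}]$ and apply \eqref{blockE} to the block $R(A,A)-R(Z^{2/3},B)$. We obtain
$$\mathcal N(A)\ll E(Z)+\mathcal N(Z^{2/3})^{1/2}\mathcal N(B)^{1/2}\ll E(Z)\log^2Z.$$

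If $A>Z^{1/2}$ we use Lemma \ref{lem:reflect} with $\sigma=0$ for $A'\le Z^{1/2}$ and $\sigma=J$ otherwise. This gives $\mathcal N(A)\ll E(Z)\log^6Z$.

For non-principal $\chi$ we have $L^*(\half+it,\chi)=\sum_{j\ge0}T_\chi(2^j,t;V_0)$. By Lemma \ref{lem:reflect} the terms with $2^j>Z^2$ contribute $O(1)$. At most one term of $\mathcal S$ is principal, and it is $\ll(1+|t|)^2$ by the Weyl bound. Thus $\mathcal S\ll E(Z)\log^{10}Z$, which means that
$$K\ll P_0+P_0^{-1/4}K.$$
Choose $P_0$ large and let $\varepsilon\to0$.
\end{proof}

Apply the Phragm\'en--Lindel\"of principle to the vector valued function $\bigl((s-1)s^{-2}L^*(s,\rho\chi_m)\bigr)_m$. With $m$ running over the same set as in $\mathcal S$, we obtain
\begin{equation}\label{offline}
\sum_m|(s-1)L^*(s,\rho\chi_m)|^4\ll Mq(\rho)\log^{B_0}\bigl(3Mq(\rho)\bigr)\,|s|^8\qquad(\re s\ge\half).
\end{equation}

\subsection{Sums of length $X^{1/3}$}
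In one range we need to control the power of the logarithm.

\begin{lem}\label{lem:window}
Let $\eta$ be a character of $\Omega_6$ and let $1\le A\le X^{0.35}$. Summing over the squarefree $m\in I$ with $X\le Nm\le2X$, we have
$$\sum_m|T_{\eta\chi_m}(A,0;V)|^3\ll X(\log X)^{1/2}(\log\log X)^C.$$
\end{lem}
\begin{proof}
We omit the character and write $\|\cdot\|_j$ for the $\ell^j$ norm over these $m$. If $A\le X^{0.3}$ let $\BB=R(A,A)$. Otherwise let $\BB=R(A,A)-R(A_1,B_1)$, where $A_1=X^{0.6}$ and $B_1=A^2/A_1$. In both cases $Y\le X^{0.7}$ and $H\le X^{0.6}$.

We first treat the subtracted term. Apply Lemma \ref{lem:reflect} to $T(A_1)$, with $\sigma=-\frac14$ for $A'\le X^{0.4}$ and $\sigma=J$ otherwise. Use \eqref{short} for $A'\le X^{0.45}$ and the trivial bound beyond. This gives $\|T(A_1)\|_2^2\ll X$. Since $AB_1\le X^{0.45}$, \eqref{short} now yields
$$\|R(A_1,B_1)T(A)\|_1\le\|T(A_1)\|_2\,\|T(B_1)T(A)\|_2\ll X(\log X)^{1/2}.$$

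It remains to bound $\|\BB\,T(A)\|_1$. By Theorem \ref{thm:fourth} and Lemma \ref{lem:block} with $P=X^{1/20}$, every contraction of $\BB^\flat$ has $\ell^2$ norm $\ll(X\log X)^{1/2}$. Let $D$ be a large fixed power of $\log X$. Split $\BB=\BB_1+\BB_2$ according to whether $N(rr')\le D$ or not in \eqref{conv}. By \eqref{epssum} and \eqref{short},
$$\|\BB_1T(A)\|_1\ll X(\log X)^{1/2}(\log D)^C.$$

In $\BB_2$ only $N(rr')\le4Y$ occurs. The Dirichlet series underlying $R^\flat$ is
$$L^*(s)L^*(s')\sum_{r,r'}\lambda^+(r,r')\,\eta\chi_m(rr')\,Nr^{-s}{Nr'}^{-s'}.$$
On $\re s=\re s'=\half+1/\log X$ the last sum is $\ll\log^CX$. Mellin inversion on these lines gives
$$\BB_2\ll\log^CX\iint\bigl|\widetilde V(s)\widetilde V(s')\,\mathcal G(s,s')L^*(s)L^*(s')\bigr|\,|ds\,ds'|.$$
Here $\mathcal G=\sum_{D<Nk\le4Y}\alpha_k\chi_m(k)$, where $|\alpha_k|\le\epsilon^-(k)Nk^{-1/2}$ and $\alpha_k$ is independent of $m$. These $k$ are squarefull, so $N\rad k\le2X^{0.35}$. By Lemma \ref{lem:orth},
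$$\|\mathcal G\|_2^2\ll1+XD^{-1/5}\sum_{k_1k_2^2\text{ is a cube}}\frac{\epsilon^-(k_1)\epsilon^-(k_2)}{N(k_1k_2)^{2/5}}\ll XD^{-1/5}.$$
Indeed, $2<7^{2/5}$, so the Euler factors of this sum converge and are $1+O(Np^{-6/5})$. Also $\mathcal G\ll\log^CX$ by \eqref{epssum}. H\"older's inequality with four exponents equal to $4$, together with \eqref{mellin} and \eqref{offline}, now gives
$$\|\BB_2T(A)\|_1\ll XD^{-1/20}\log^CX\ll X.\qedhere$$
\end{proof}

\section{The multiple Dirichlet series}\label{sec:mds}

\subsection{Definition}
For $\mathbf u=(u_1,u_2,u_3)$ define
$$\ZZ(v,\mathbf u)=\sum_{m\in\FF}\frac{\gamma(m)^2}{Nm^{1+v}}\prod_{i=1}^3\Lambda(u_i,\overline\chi_m).$$
This is symmetric in $\mathbf u$. By \eqref{hecke},
\begin{equation}\label{centre}
\ZZ(v,0)=\Gamma_0(\half)^3\sum_{m\in\FF}\frac{|L(\half,\chi_m)|^2L(\half,\chi_m)}{Nm^{1+v}}.
\end{equation}
We describe tube domains by their real parts. By \eqref{hecke} and \eqref{offline} the series converges absolutely over the convex set
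$$\mathcal A=\Bigl\{|u_i|<\tfrac14,\quad\sum_i\max(0,-u_i)<v<1\Bigr\}.$$
Put
$$\delta=v+\frac{u_1+u_2+u_3}3,\qquad\ell_i=v+u_1+u_2+u_3-u_i,\qquad\Delta=\ell_1\ell_2\ell_3.$$

We use Bochner's theorem, Theorem 2.5.10 of \cite{Ho}, in the following form. Let $h$ be holomorphic over a bounded connected open subset of $\R^4$, and suppose that $h(z)\ll(1+|z|)^C$ over its compact subsets. Then $h$ extends to the tube over the convex hull. Moreover, for large fixed $x_0$,
$$x\mapsto\log\sup_{\re z=x}|h(z)|\prod_j|z_j+x_0|^{-C}$$
is bounded above on compact subsets of the hull and is convex. The last assertion follows from the three lines theorem, since the extension of a function takes no new values.

\subsection{Continuation in one direction}
Let $(n;n_1,n_2,n_3)$ be one of
$$(6;2,2,2),\qquad(3;2,1,1),\qquad(3;1,1,1).$$
For $\mathbf a\in I^3$ put $k(\mathbf a)=a_1^{n_1}a_2^{n_2}a_3^{n_3}$. In each case $(\frac{k(\mathbf a)}c)_n$ is a product of cubic characters $\chi_c(a_i)$ and their conjugates. Let $d$ be squarefree. By a \emph{series of level $d$} we mean
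$$\YY(w,\mathbf s)=\sum_{(a_1a_2a_3,d)=1}\ \prod_i\frac{\rho_i(a_i)}{Na_i^{s_i}}\ D\bigl(w;fk(\mathbf a),\Psi\bigr),$$
where $f\mid d^{n-1}$, $\rho_i=\eta_i\chi_{f_i}$ is admissible with $f_i\mid d^2$, and $|\Psi|\le1$. Let $\YY^\flat$ denote a series of level $1$ in which the sum defining $D$ is restricted to squarefree $c$.

We use the coordinates $z=(z_0,\dots,z_3)=(w-1,s_1-\half,s_2-\half,s_3-\half)$. Put
$$\xi=\Bigl(-1,\frac{n_1}2,\frac{n_2}2,\frac{n_3}2\Bigr),\qquad\Delta'=\prod_{i:\,n_i=1}(z_0+z_i).$$
For a small absolute constant $\theta_0>0$ define the open convex set
$$\mathcal V=\{\theta\xi+x : 0\le\theta\le\theta_0,\ x\in(0,\theta_0)^4\}.$$

We record one local estimate. For $\re w\ge0.99$ and $\re s_i\ge0.49$,
\begin{equation}\label{local}
\sum_{l\ge2}\ \sum_{b_i\mid p^\infty}\bigl|g_n(k(\mathbf b),p^l)\,Np^{-lw}Nb_1^{-s_1}Nb_2^{-s_2}Nb_3^{-s_3}\bigr|\ll Np^{-1.9}.
\end{equation}
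Indeed, if $l=2$ then $k(\mathbf b)=p$, and by \eqref{gbound} the term is at most $Np^{-1.97}$. If $l\ge3$ then $b_1b_2b_3=p^j$ with $j\ge1$, and the term is at most $Np^{-0.49(l+j)}$.

\begin{lem}\label{lem:level}
If $\YY$ has level $d$ then $\Delta'\YY$ is holomorphic over $\mathcal V$. For $\re z=\theta\xi+x$ as above,
$$\Delta'\YY\ll Nd^{7/8}\,(\min_jx_j)^{-C}(1+|z|)^C.$$
\end{lem}
\begin{proof}
Let $\iota$ be the involution $w\mapsto1-w$, $s_i\mapsto s_i+n_i(w-\half)$. Note that it takes the point $z=0$ to $z=\xi$. Put
$$h=\bigl((w-\half)^2-n^{-2}\bigr)\prod_i(s_i-1)\bigl(s_i+n_i(w-\half)-1\bigr)\cdot\zeta^*(nw-\tfrac n2+1)\,\YY.$$
For a large constant $C_2$ we consider three regions, each intersected with $s_i<C_2+1$.

The first is $\mathcal R_1=\{1<w<2,\ s_i>\half\}$. In the sum defining $D$ write $c=c_1r$, where $r$ is composed of the primes $p$ with $p\mid d$ or $p^2\mid c$, and $c_1$ is squarefree and prime to $dr$. The terms with $(k(\mathbf a),c_1)\ne1$ vanish. Summing first over $\mathbf a$ and using \eqref{gmult} we get
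$$\YY=\sum_c\frac{\Psi(c)}{Nc^w}\Bigl(\sum_{\substack{b_i\mid r^\infty\\(b_i,d)=1}}g_n(fk(\mathbf b),c)\prod_i\frac{\rho_i(b_i)}{Nb_i^{s_i}}\Bigr)\prod_iL^*_{dr}(s_i,\rho_i\chi_c^{\pm1}).$$
The subscript means that the Euler factors at $dr$ are removed. We have $|g_n(fk(\mathbf b),c)|=|g_n(fk(\mathbf b),r)|$. For fixed $r$, \eqref{offline} and H\"older's inequality give
$$\sum_{Nc_1\le M}\prod_i|(s_i-1)L^*_{dr}(s_i,\rho_i\chi_c^{\pm1})|\ll M\log^C(2M)\,\bigl(N\rad(dr)\bigr)^{4/5}(1+|z|)^C.$$
In the remaining sum over $r$ and $\mathbf b$, a prime $p\nmid d$ contributes $1+O(Np^{-1.1})$ by \eqref{local}. A prime $p\mid d$ contributes $O(1)$ by \eqref{gbound}. Hence $h$ is holomorphic over $\mathcal R_1$ and
\begin{equation}\label{R1}
h\ll Nd^{5/6}(\re w-1)^{-C}(1+|z|)^C.
\end{equation}

The second is $\mathcal R_2=\{-1<w<2,\ s_i>C_2\}$. By \eqref{kubconv}, $h$ is holomorphic and of polynomial growth there.

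The third is $\mathcal R_3=\{-1<w<0,\ s_i+n_i(w-\half)>\half\}$. Over $\mathcal R_2\cap\mathcal R_3$ apply Theorem \ref{thm:kubota} termwise, and expand its coefficients in characters of the class of $k(\mathbf a)$. This expresses $h$ as a sum of boundedly many functions $h'\circ\iota$, where each $h'$ comes from a series of level $d$. The coefficients are holomorphic and $\ll Nd^C(1+|w|)^C$. So $h$ extends over $\mathcal R_3$, where
\begin{equation}\label{R3}
h\ll Nd^{C}\,|\re w|^{-C}(1+|z|)^C.
\end{equation}

The union of the three regions is connected, so Bochner's theorem applies. Let $\varepsilon=\min x_j$ and let
$$y'=\iota(\varepsilon,\varepsilon,\varepsilon,\varepsilon)=\xi+\varepsilon(-1,1+n_1,1+n_2,1+n_3)\in\mathcal R_3.$$
If $\theta_0\le\frac16$ then $\theta\xi+x=(1-\theta)y+\theta y'$, where $y\in\mathcal R_1$ has all its coordinates at least $\varepsilon/2$. Interpolating between \eqref{R1} and \eqref{R3} gives the exponent $\frac56+C\theta\le\frac78$, provided that $\theta_0$ is small. Finally, $h/(\Delta'\YY)$ is holomorphic and bounded away from zero over $\mathcal V$.
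\end{proof}

\begin{lem}\label{lem:flat}
Lemma \ref{lem:level} holds for $\YY^\flat$, with $d=1$.
\end{lem}
\begin{proof}
Insert $\mu^2(c)=\sum_{d^2\mid c}\mu(d)$. Write $c=rc'$ and $a_i=b_ia_i'$, where $r$ and the $b_i$ divide $d^\infty$, while $c'$ and the $a_i'$ are prime to $d$. By \eqref{gmult} and reciprocity,
$$g_n(k(\mathbf a),c)=\pm\,g_n(k(\mathbf b),r)\,\overline{\Bigl(\frac{k(\mathbf a')}r\Bigr)}_n\,g_n(fk(\mathbf a'),c').$$
Here $f$ is the $n^{th}$ power free part of $k(\mathbf b)r^{n-2}$, and the sign is a class function of $c'$. Thus, where all the series converge absolutely,
\begin{equation}\label{sieve}
\YY^\flat=\sum_d\mu(d)\sum_{d^2\mid r\mid d^\infty}\ \sum_{b_i\mid d^\infty}\frac{g_n(k(\mathbf b),r)}{Nr^w}\prod_i\frac{\rho_i(b_i)}{Nb_i^{s_i}}\ \YY_{d,r,\mathbf b}.
\end{equation}
Here $\YY_{d,r,\mathbf b}$ is a series of level $d$ with the additional condition $(c',d)=1$.

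We remove this condition one prime at a time. Let $D^{(e)}$ denote the part of $D$ with $(c,e)=1$. If $p\nmid ek$ and $0\le j<n$, then only $p\nmid c$ and $p^{j+1}\,\|\,c$ occur in $D^{(e)}(w;p^jk,\Psi)$. Hence
$$D^{(ep)}(w;p^jk,\Psi)=D^{(e)}(w;p^jk,\Psi)-\overline{\Bigl(\frac kp\Bigr)}_n^{\,j+1}\frac{g_n(p^j,p^{j+1})}{Np^{(j+1)w}}D^{(ep)}(w;p^{j'}k,\Psi'),$$
where $0\le j'<n$, $j'\equiv-j-2\pmod n$, and $\Psi'(c)=\pm\Psi(p^{j+1}c)$ is a class function. For $\re w\ge0.99$ the coefficient of the last term has modulus less than $\frac12$, so the relation may be iterated indefinitely. The powers of $(\frac kp)_n$ are absorbed into the $\rho_i$. It follows that $\YY_{d,r,\mathbf b}$ is a sum of series of level $d$. Its coefficients are holomorphic in $w$, and their absolute values add up to at most $2^{\nu(d)}$.

By \eqref{local} and Lemma \ref{lem:level}, the contribution of $d$ to $\Delta'\YY^\flat$ over $\mathcal V$ is
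$$\ll C^{\nu(d)}Nd^{-1.9+7/8}(\min x_j)^{-C}(1+|z|)^C,$$
which is summable. By \eqref{R1}, the expansion also converges over $\mathcal R_1$ away from $s_i=1$. So it is the continuation of $\YY^\flat$.
\end{proof}

\subsection{Continuation to a half space}

\begin{thm}\label{thm:cont}
There is $\varepsilon_0>0$ such that $\Delta\ZZ$ is holomorphic over
$$\mathcal U=\{|v|<\varepsilon_0,\ |u_i|<\varepsilon_0,\ \delta>0\}$$
and satisfies there
\begin{equation}\label{growth}
\Delta\ZZ\ll(\re\delta)^{-C}(1+|v|)^C\exp\bigl(-|\im u_1|-|\im u_2|-|\im u_3|\bigr).
\end{equation}
\end{thm}
\begin{proof}
Apply \eqref{hecke} to none, to the first, or to all three of the factors in $\ZZ$. The power of the Gauss sum becomes $\gamma^2$, $\gamma$ or $\overline\gamma$ respectively.

Each $m\in\FF$ equals $c$ or $-2c$ with $c\in I$. The condition $m\equiv1\pmod9$, the quotient $\gamma(m)/\gamma(c)$ and the Euler factors above $6$ depend only on the class of $c$ in $\Omega_3$. For squarefree $c$ we have
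\begin{gather*}
\gamma(c)^2\,\overline{\chi_c(a_1a_2a_3)}=\Psi_0(c)g_6(a_1^2a_2^2a_3^2,c),\\
\gamma(c)\chi_c(a_1)\overline{\chi_c(a_2a_3)}=g_3(a_1^2a_2a_3,c),\qquad
\overline{\gamma(c)}\chi_c(a_1a_2a_3)=\overline{g_3(a_1a_2a_3,c)}.
\end{gather*}
The first identity uses Lemma \ref{lem:sextic}. So in each case $\ZZ/\prod_i\Gamma_0(s_i)$ is a finite sum of series $\YY^\flat$, with coefficients that are holomorphic and bounded for $\re s_i\ge\frac14$. In the third case the Dirichlet coefficients are conjugated, which does not affect Lemma \ref{lem:flat}. The data are as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
type & $z$ & $\xi$ in the coordinates $(v,\mathbf u)$ & $\Delta'$\\ \hline
$(6;2,2,2)$ & $(v,u_1,u_2,u_3)$ & $(-1,1,1,1)$ & $1$\\
$(3;2,1,1)$ & $(v+u_1,-u_1,u_2,u_3)$ & $(0,-1,\frac12,\frac12)$ & $\ell_2\ell_3$\\
$(3;1,1,1)$ & $(v+u_1+u_2+u_3,-\mathbf u)$ & $(\frac12,-\frac12,-\frac12,-\frac12)$ & $\Delta$
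\end{tabular}
\end{center}
Permuting the $u_i$ in the second row, we obtain five convex sets $\mathcal V_j$ with directions $\xi_j$. Each of them meets $\mathcal A$, since a point whose $z$ coordinates are small and positive lies in $\mathcal A$.

We apply Bochner's theorem to $\Delta\ZZ/\prod_i\Gamma_0(\half+u_i)$, starting from $\mathcal A$ and adjoining the $\mathcal V_j$ one at a time. At each step the intersection of the current domain with $\mathcal V_j$ is convex and meets $\mathcal A$. So the continuations are compatible, and we obtain a continuation over the convex hull of all these sets.

The five vectors $\xi_j$ lie in the hyperplane $\delta=0$, and the origin is interior to their convex hull in that hyperplane. Indeed, three of them span a plane and have sum zero, while the other two point in opposite directions out of this plane. Let $y_j$ be the vector whose $z$ coordinates in the $j^{th}$ case are all equal, normalized by $\delta(y_j)=1$. The table shows that these coordinates are positive. Thus, for small $\varepsilon>0$, Lemma \ref{lem:flat} gives the bound $\varepsilon^{-C}(1+|z|)^C$ over the five points $\theta_0\xi_j+\varepsilon y_j$. These points lie in the hyperplane $\delta=\varepsilon$. Their convex hull contains all the points of that hyperplane within a fixed distance of the origin. Convexity and Stirling's formula now give \eqref{growth}.
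\end{proof}

\subsection{The polar part}
Let $\varrho=\pi/(3\sqrt3)$ be the residue of $\zeta_F$ at $1$. For a prime ideal $\mathfrak p\nmid3$ put
$$E_{\mathfrak p}(\mathbf s)=\sum_{\substack{l_1,l_2,l_3\ge0\\ l_1+l_2\equiv l_3\ (3)}}N\mathfrak p^{-l_1s_1-l_2s_2-l_3s_3}.$$
Define $G_0$ by
\begin{equation}\label{residue}
\frac{\varrho}{12\zeta_F(2)}\prod_i(1-3^{-s_i})^{-1}\prod_{\mathfrak p\nmid3}\frac{1+N\mathfrak p\,E_{\mathfrak p}(\mathbf s)}{1+N\mathfrak p}=\zeta_F(s_1+s_3)\zeta_F(s_2+s_3)G_0(\mathbf s).
\end{equation}
The only terms of $E_{\mathfrak p}$ of degree $1$ or $2$ are $N\mathfrak p^{-s_1-s_3}$ and $N\mathfrak p^{-s_2-s_3}$. So $G_0$ is holomorphic and bounded for $\re s_i\ge\frac25$. Let $G_3(\mathbf u)$ be $\prod_i\Gamma_0(s_i)$ times \eqref{residue}, evaluated at $\mathbf s=(\half-u_1,\half-u_2,\half+u_3)$. It is symmetric in $u_1,u_2$. Define $G_1,G_2$ by permuting the indices, and put
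$$\Pi(v,\mathbf u)=\sum_{i=1}^3\frac{G_i(\mathbf u)}{\ell_i}.$$

\begin{lem}\label{lem:polar}
1. $\Delta\Pi$ is a polynomial in $v$ of degree at most $2$. For $|\re u_i|\le\frac1{20}$ its coefficients are holomorphic and $\ll\exp(-\sum|\im u_i|)$. Its value at $v=0$, $\mathbf u=0$ is $\varrho^2\,\Gamma_0(\half)^3G_0(\half,\half,\half)$.

2. After decreasing $\varepsilon_0$, the function $\mathcal H=\ZZ-\Pi$ is holomorphic over $\mathcal U$ and is bounded by the right hand side of \eqref{growth}.
\end{lem}
\begin{proof}
The function $\Delta\Pi\prod_{i<j}(u_i-u_j)$ is holomorphic for $|\re u_i|<\frac1{10}$ and antisymmetric in $\mathbf u$. So it is divisible by each $u_i-u_j$, and $\Delta\Pi$ is holomorphic. The bound follows from Stirling's formula, using Cauchy's formula near the diagonals. On $\ell_3=0$ we have $\Delta\Pi=(u_3-u_1)(u_3-u_2)G_3(\mathbf u)$. Letting $\mathbf u\to0$ gives the stated value. This proves Part 1.

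For Part 2, apply \eqref{hecke} to the first two factors of $\ZZ$. The term $m=1$ is holomorphic over $\mathcal U$. The remaining terms give $\prod_i\Gamma_0(s_i)$ times
$$\ZZ_0(w,\mathbf s)=\sum_{1\ne m\in\FF}\frac{L(s_1,\chi_m)L(s_2,\chi_m)L(s_3,\overline\chi_m)}{Nm^w},$$
with $\mathbf s$ as in the definition of $G_3$ and $w=1+\ell_3$. By \eqref{offline} this is holomorphic for $\re w>1$, $\re s_i>\half$.

For large $\re s_i$, expand the $L$-functions as sums over ideals $\mathfrak a_i$. Let $k$ be the primary generator of the part of $\mathfrak a_1\mathfrak a_2\mathfrak a_3^2$ prime to $3$. Then
$$\sum_{m\in\FF}\Bigl(\frac mk\Bigr)_3Nm^{-w}=\frac19\sum_\eta\frac{L(w,\phi_\eta)}{L(2w,\phi_\eta^2)},\qquad\phi_\eta=\eta\cdot\Bigl(\frac\cdot k\Bigr)_3.$$
Here $\eta$ runs over the nine characters of the primary classes modulo $9$, and the Euler factors at $3k$ are omitted. In $\re w>\frac34$ there is a pole only if $k$ is a cube. It is then a simple pole at $w=1$ with residue
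$$\frac{\varrho}{12\zeta_F(2)}\prod_{\mathfrak p\mid k}\frac{N\mathfrak p}{1+N\mathfrak p}.$$
The growth in $k$ is polynomial. Hence $(w-1)\ZZ_0$ is holomorphic for $\re w>\frac34$, $\re s_i>C$, and its value at $w=1$ is \eqref{residue}. By Bochner's theorem the same holds in a convex tube containing all the points with $\re w=1$, $\re s_i>\half$.

This tube meets $\mathcal U$ in a convex set, which meets $\mathcal A$, so the two continuations of $\ZZ$ agree on it. It contains the points near the origin with $\ell_3=0$ and $u_1,u_2<0<u_3$, since $\delta>0$ at these points. Therefore $\Delta\ZZ-\Delta\Pi$ vanishes on an open part of the hyperplane $\ell_3=0$, and hence on all of its part over $\mathcal U$. By symmetry it is divisible by $\Delta$. The bound follows from \eqref{growth}, Part 1 and the maximum principle in $v$, applied on a circle of radius $\asymp\re\delta$ which stays at distance $\gg\re\delta$ from the three zeros of $\Delta$.
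\end{proof}

\section{The asymptotic formula}\label{sec:main}

\begin{thm}\label{thm:main}
Let $W$ be smooth with compact support in $(0,\infty)$. As $X\to\infty$,
\begin{multline*}
\sum_{m\in\FF}W\Bigl(\frac{Nm}X\Bigr)|L(\half,\chi_m)|^2L(\half,\chi_m)\\
=c_2X(\log X)^2+c_1X\log X+O\bigl(X(\log X)^{1/2}(\log\log X)^C\bigr).
\end{multline*}
The constants are determined by
$$\Gamma_0(\half)^{-3}\operatorname*{Res}_{v=0}\widetilde W(1+v)\Pi(v,0)X^v=c_2(\log X)^2+c_1\log X+c_0.$$
In particular,
$$c_2=\frac{\varrho^3\,\widetilde W(1)}{54\,\zeta_F(2)(1-3^{-1/2})^3}\prod_{\mathfrak p\nmid3}\Bigl(1-\frac1{N\mathfrak p}\Bigr)^2\frac{1+N\mathfrak p\,E_{\mathfrak p}}{1+N\mathfrak p},$$
where, with $x=N\mathfrak p^{-1/2}$,
$$E_{\mathfrak p}=E_{\mathfrak p}(\half,\half,\half)=\frac13\Bigl(\frac1{(1-x)^3}+\frac{2+x}{(1+x+x^2)^2}\Bigr).$$
\end{thm}
\begin{proof}
By \eqref{centre} and Mellin inversion, $\Gamma_0(\half)^3$ times the moment equals
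$$\frac X{2\pi i}\int_{(\varepsilon_0/2)}\widetilde W(1+v)\bigl(\Pi(v,0)+\mathcal H(v,0)\bigr)X^v\,dv.$$
By Lemma \ref{lem:polar}, $\Pi(v,0)$ is a rational function whose only pole is a triple pole at $v=0$. Moving the contour to the left gives the main terms and the formula for $c_2$, with an error $O(X)$. It remains to bound the integral involving $\mathcal H$. Denote it by $\mathcal E$.

For $m\ne1$ define
$$\vartheta_m(A)=A^{-1/2}\sum_{\mathfrak a}\overline\chi_m(\mathfrak a)\exp\Bigl(-\frac{\kappa N\mathfrak a}A\Bigr)=\frac1{2\pi i}\int_{(0)}\Lambda(u,\overline\chi_m)A^u\,du.$$
For $\mathbf x\in\R^3$ and large $X$ put
\begin{align*}
S(\mathbf x)&=\sum_{m\in\FF}W\Bigl(\frac{Nm}X\Bigr)\gamma(m)^2\prod_i\vartheta_m\bigl(X^{1/3}\exp(x_i)\bigr)\\
&=\frac X{(2\pi i)^4}\int\widetilde W(1+v)\,\ZZ(v,\mathbf u)\,X^{\delta}\exp(\mathbf x\cdot\mathbf u)\,dv\,d\mathbf u,
\end{align*}
where $\re v=\varepsilon_0/2$ and $\re\mathbf u=0$. Write $S=S_\Pi+S_{\mathcal H}$ according to $\ZZ=\Pi+\mathcal H$.

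In $S_{\mathcal H}$, move the contour within $\mathcal U$ to $\re u_i=-\frac{\varepsilon_0}2\operatorname{sgn}x_i$ and $\re\delta=1/\log X$. Lemma \ref{lem:polar} gives
$$S_{\mathcal H}(\mathbf x)\ll X(\log X)^C\exp\Bigl(-\frac{\varepsilon_0}2\sum_i|x_i|\Bigr).$$
By Fourier inversion, $\mathcal E=\int_{\R^3}S_{\mathcal H}(\mathbf x)\,d\mathbf x$. Let $\mathcal C$ be the cube $|x_i|\le C_3\log\log X$, with $C_3$ large. Then
$$\mathcal E=\int_{\mathcal C}\bigl(S(\mathbf x)-S_\Pi(\mathbf x)\bigr)\,d\mathbf x+O(X).$$

In $S_\Pi$, move the contour to $\re u_i=\frac1{20}$, $\re v=-\frac1{12}$. No pole is crossed, since the $\re\ell_i$ remain positive. On the new contour $\re\delta=-\frac1{30}$. Thus $S_\Pi\ll X^{29/30}(\log X)^C$ on $\mathcal C$.

Finally we bound $S$ on $\mathcal C$. Separating the part $\mathfrak b$ of $\mathfrak a$ above $6$, we have
$$\overline{\vartheta_m(A)}=\sum_{\mathfrak b\mid6^\infty}\chi_m(\mathfrak b)\sum_{A'=1,2,4,\dots}\Bigl(\frac{A'}A\Bigr)^{1/2}\exp(-y/4)\,T_{\chi_m}(A',0;V^{(y)}),$$
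where $y=\kappa A'N\mathfrak b/A$ and $V^{(y)}(x)=U(x)\exp(y/4-xy)$. The derivatives of these weights are bounded uniformly in $y$. The sum of the coefficients $(A'/A)^{1/2}\exp(-y/4)$ is $\ll\sum_{\mathfrak b}N\mathfrak b^{-1/2}\ll1$. For $A\le X^{1/3}(\log X)^{C_3}$ the terms with $A'>X^{0.34}$ are negligible. We treat $m=c$ and $m=-2c$ separately, taking $\eta=\chi_{-2}$ in the second case. Minkowski's inequality and Lemma \ref{lem:window} give
$$\sum_{m\in\FF,\ Nm\asymp X}|\vartheta_m(A)|^3\ll X(\log X)^{1/2}(\log\log X)^C.$$
By H\"older's inequality, the same bound holds for $S(\mathbf x)$ on $\mathcal C$. Since $\mathcal C$ has volume $\ll(\log\log X)^3$, the theorem follows.
\end{proof}

\end{document}
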